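\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Cyl}{\operatorname{Cyl}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{A Linear Threshold for Circle Actions of Random Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group with $m\ge2$ generators and $q$ independent uniformly random cyclically reduced relators of length $n$. We determine, up to a power of $\log n$, the number of relators at which $G$ stops acting on the circle. If $q\ge Cn$, then with probability tending to $1$ every action of $G$ by homeomorphisms of the circle or the line has image of order at most two. If $q\le n/(\log n)^5$, then with probability tending to $1$ the group $G$ acts faithfully on the circle. Thus random groups of positive density have no infinite circularly orderable quotient, while generic few-relator groups are circularly orderable.

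The first result follows from a displacement inequality that holds simultaneously for all harmonic actions of a free group. The second follows from a deterministic criterion for solving small cancellation systems of equations in the group of circle homeomorphisms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Random groups and one-dimensional dynamics}

Random groups are expected to have few actions on small spaces, and in Gromov's density model~\cite{Gro93,Oll05} several theorems confirm this. At every positive density, a random group fixes a point in every action on a simplicial tree~\cite{DGP11}, and its linear representations of a fixed degree have image of order at most two~\cite{KL19}. Orlef~\cite{Orl17} proved that it has no nontrivial left-orderable quotient, that is, no nontrivial orientation-preserving action on the line.

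The circle is a different problem. A relator that acts trivially on the circle may lift to a nonzero integer translation of the line, and a random group has a large second cohomology group in which this Euler class could live. At densities above $1/3$, property~(T)~\cite{Zuk03,KK13} and a theorem of Navas~\cite{Nav02} exclude infinite groups of $C^{1+\alpha}$ diffeomorphisms for $\alpha>1/2$. That argument does not reach homeomorphisms. In the few-relator model, a presentation with fewer relators than generators acts through an infinite cyclic quotient, and a torsion-free one-relator group is left-orderable~\cite{Bro84,How82}. These constructions are unavailable once the abelianization is finite. To our knowledge, the question whether a random group acts on the circle by homeomorphisms has remained open in both models. We answer it in both, and the answers are opposite.

We fix $m\ge2$ and write
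\[
 F=F(a_1,\dots,a_m),\qquad G_R=\langle a_1,\dots,a_m\mid r_1,\dots,r_q\rangle .
\]
A \emph{random tuple} $R=(r_1,\dots,r_q)$ consists of independent uniformly random cyclically reduced words of length $n$. The number $q$ may depend on $n$.

\begin{mainthm}[No actions above the threshold]\label{A}
There are $C,c>0$, depending only on $m$, such that the following holds for $n\ge C$ and $q\ge Cn$. With probability at least $1-e^{-cq}$, every action of $G_R$ by homeomorphisms of the circle or the line has image of order at most two, and has trivial image if $n$ is odd.
\end{mainthm}

For even $n$, word length modulo $2$ gives an action of order two, so the exception is necessary.

\begin{mainthm}[Faithful actions below the threshold]\label{B}
Suppose that $1\le q\le n/(\log n)^5$. With probability tending to $1$ as $n\to\infty$, uniformly in $q$, the group $G_R$ embeds in $\Homeo_+(S^1)$.
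\end{mainthm}

\begin{cor}[The two standard models]
The following hold with probability tending to $1$ as $n\to\infty$.
\begin{enumerate}[(1)]
\item If $q=\lfloor(2m-1)^{dn}\rfloor$ with $d>0$, then $G_R$ has no circularly orderable quotient of order greater than two.
\item If $q$ is fixed, then $G_R$ is circularly orderable, and a central extension of $G_R$ by $\Z$ is left-orderable.
\end{enumerate}
\end{cor}

Indeed, a countable group is circularly orderable exactly when it embeds in $\Homeo_+(S^1)$, and the lifts of its elements act faithfully on $\R$. Theorem~\ref{A} also strengthens Orlef's theorem, by reducing the number of relators from exponential to linear in $n$.

\subsection{Uniform displacement}

Our starting point is an idea of Kapovich~\cite{Kap26}. He controls a random word $W$ under all automorphisms $\phi$ of $F$ at once, by proving that the cyclic length of $\phi(W)$ is at least $c\,|W|\,\Lambda(\phi)$, where $\Lambda(\phi)$ is the displacement of the generators in the corresponding tree. Normalizing this displacement makes the family of trees relatively compact. The infinitely many inequalities then follow from finitely many conditions on $W$; see~\cite[Lemma~4.2 and Proposition~4.3]{Kap26}.

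We carry this scheme from trees to one-manifolds. The normalization is supplied by the harmonic coordinates of Deroin, Kleptsyn, Navas and Parwani~\cite{DKNP13}, whose compactness properties go back to that paper and to Deroin~\cite{Der13}. Let $F^+\le F$ be the subgroup of words of even length. Let $S$ be the set of reduced words of length two, and let $\mu$ be the law of a product of two independent uniform letters. All actions are on the right. An orientation-preserving action of $F^+$ on $M=\R$ or $M=\R/\Z$ is \emph{harmonic} if
\[
 \sum_g\mu(g)\,(x\cdot g)=x\quad(M=\R),\qquad
 \sum_g\mu(g)\,|I\cdot g|=|I|\quad(M=\R/\Z)
\]
for all points $x$, respectively all arcs $I$. Put
\[
 \delta(g)=\sup_{x\in M}\dist(x\cdot g,x),\qquad \Lambda=\max_{g\in S}\delta(g),\qquad
 D=\begin{cases}\sqrt n\,\Lambda,&M=\R,\\ \min\{1,\sqrt n\,\Lambda\},&M=\R/\Z.\end{cases}
\]

\begin{mainthm}[Uniform displacement]\label{C}
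There are $C,c>0$, depending only on $m$, such that the following holds for $n\ge C$ and $q\ge Cn$. With probability at least $1-e^{-cq}$, every harmonic action of $F^+$ satisfies
\[
 \max_{i,j}\delta(r_i^{-1}r_j)\ge cD.
\]
\end{mainthm}

Here compactness must be made quantitative. We show that a discretization with $O(n)$ cells follows most words of length $n$ accurately, whatever the action. This produces $e^{O(n)}$ test sets of words, each of positive density, and it suffices for the relators to meet all of them. The device of meeting a finite family of large sets of words is taken from~\cite{DGP11,Orl17}, and a similar count of representations appears in~\cite{KL19}.

\subsection{A closing criterion}

For Theorem~\ref{B} we must solve $r_1=\dots=r_q=1$ in $\Homeo_+(S^1)$, with possibly far more equations than unknowns. Theorem~\ref{thm:closing} does so when each relator contains two \emph{windows}: subwords that contract almost the whole circle into a tiny arc and then expand it again. Changing a generator on the tiny arc has a large effect on that relator. Small cancellation makes its effect on the other relators so sparse that the equations become a contraction. Fragmentation of homeomorphisms and self-similar fixed points~\cite{Hut81} are classical ingredients. The use of a free edge in each $2$-cell to obtain faithfulness is inspired by the theory of one-relator groups~\cite{How82,LW17}.

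\begin{rem}[What remains open]
We do not remove the factor $(\log n)^5$. We also do not control the Euler class of the actions in Theorem~\ref{B}, so we do not decide whether $G_R$ is left-orderable for fixed $q\ge m$.
\end{rem}

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and states the results we quote. Sections~\ref{sec:harmonic} and~\ref{sec:test} prove Theorems~\ref{C} and~\ref{A}. Section~\ref{sec:closing} proves the closing criterion, and Section~\ref{sec:windows} verifies it for random relators.

\section{Preliminaries}\label{sec:prelim}

\subsection{Words and overlaps}

Put $\Sigma=\{a_1,\dots,a_m\}^{\pm1}$, $\beta=2m-1$, $a=a_1$ and $b=a_2$. Constants depend only on $m$, and unnumbered constants may change from line to line. There are $2m\beta^{n-1}$ reduced words of length $n$, and at least two thirds of them are cyclically reduced.

A tuple $R$ has \emph{overlaps less than $p$} if no word of length $p$ occurs twice in the cyclic words $r_j^{\pm1}$. Two occurrences are distinct if they differ in the index $j$, the sign, or the position.

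\begin{lem}[{Overlap tail \cite[Corollary~5.3]{Kap26}}]\label{lem:overlap}
For $1\le p\le n/4$, a random tuple has overlaps less than $p$ with probability at least $1-4q^2n^2(2m-2)^{-p/18}$.
\end{lem}

\subsection{Actions and orders}

An \emph{arc} is a closed, nondegenerate, proper arc of the circle. Affine maps between arcs are taken with respect to arc length. We use the following standard facts; see~\cite{Ghy01,DNR}.

\begin{prop}[Order facts]\label{prop:orders}
The following hold.
\begin{enumerate}[(1)]
\item Free groups are left-orderable, and so are direct limits of left-orderable groups.
\item If a countable group has an orientation-preserving action on the circle with a left-orderable point stabilizer, then it embeds in $\Homeo_+(S^1)$.
\item An orientation-preserving action of a finitely generated group on $\R$ without a global fixed point either has a closed discrete orbit, in which case the group surjects onto $\Z$, or is semiconjugate to a minimal action.
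\end{enumerate}
\end{prop}

In part~(1), the maps of the direct system need not be injective, since failure of left-orderability is witnessed by finitely many nontrivial elements and finitely many relations. For part~(2), blow up the orbit and let the stabilizer act faithfully on the inserted interval.

\begin{thm}[{Deroin--Kleptsyn--Navas--Parwani \cite[Section~8]{DKNP13}}]\label{thm:DKNP}
Let a group act minimally on $\R$ by orientation-preserving homeomorphisms. Let $\nu$ be a symmetric probability measure whose support is a finite generating set. Then the action is conjugate to one satisfying $\sum_g\nu(g)(x\cdot g)=x$ for all $x$.
\end{thm}

\section{Harmonic actions}\label{sec:harmonic}

\subsection{Normalization}

\begin{lem}[Harmonic models]\label{lem:model}
If a quotient $H$ of $F^+$ has a nontrivial orientation-preserving action on the circle or the line, then some nontrivial harmonic action of $F^+$ factors through $H$.
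\end{lem}

\begin{proof}
Suppose first that $H$ acts on the circle without a finite orbit, and take a $\mu$-stationary probability measure. It has no atoms, since the atoms of maximal mass would form a finite invariant set. Its null arcs are permuted by $H$. Parametrizing the circle by this measure therefore gives a harmonic action, which has no fixed point.

If there is a finite orbit, $H$ acts on it through a cyclic group. When that group is nontrivial, let it act by rotations. In the remaining cases, a component of the complement of the global fixed set gives an action on $\R$ without a global fixed point. By Proposition~\ref{prop:orders}(3), we may use either translations or Theorem~\ref{thm:DKNP}.
\end{proof}

Consider a harmonic action on $\R$. Put $L=(2m)^2$ and
\[
 \sigma=\sup\{|y\cdot g-y|:y\in\R,\ g\in S\}.
\]
For $y\in\R$ define $f_y\colon F\to\R$ by $f_y(g)=y\cdot g$ for $g\in F^+$, and let $f_y(g)$ be the average of $f_y(gs)$ over $s\in\Sigma$ for $g\notin F^+$. Then $f_y$ is a harmonic function on the Cayley tree of $F$, and its values at adjacent vertices differ by at most $\sigma$.

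\begin{lem}[Basic estimates]\label{lem:basic}
For a harmonic action on $\R$ the following hold.
\begin{enumerate}[(1)]
\item For every interval $I$ and every $j\ge0$, the average of $|I\cdot v|$ over reduced words $v$ of length $2j$ is $|I|$.
\item Every $g\in S$ is $L$-Lipschitz.
\item We have $\sigma<\infty$, and $\max_{g\in S}|y\cdot g-y|\ge\sigma/(2L)$ for every $y$.
\end{enumerate}
\end{lem}

\begin{proof}
For $I=[y,y']$, part~(1) is the mean value property of $f_{y'}-f_y$. Part~(2) follows from $\sum\mu(g)|I\cdot g|=|I|$ and $\mu(g)=1/L$ for $g\in S$.

For part~(3) we use the area argument of~\cite{DKNP13}. Put
\[
 A_g(y)=\int_{y\cdot g^{-1}}^{y}(x\cdot g-y)\,dx .
\]
This function is locally Lipschitz, with derivative $(y\cdot g-y)+(y\cdot g^{-1}-y)$. Since $\mu$ is symmetric, $\sum\mu(g)A_g$ is a constant $A$. Monotonicity and part~(2) give, for $g\in S$,
\[
 \frac{(y\cdot g-y)^2}{2L}\le A_g(y)\le|y\cdot g-y|\,|y\cdot g^{-1}-y| .
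\]
Writing $\ell(y)=\max_{g\in S}|y\cdot g-y|$, we obtain $\ell(y')^2/(2L^2)\le A\le\ell(y)^2$ for all $y,y'$.
\end{proof}

\begin{lem}[Lifting]\label{lem:lift}
Every harmonic action on $\R/\Z$ lifts to a harmonic action on $\R$ with $\Lambda\le\sigma\le6\Lambda$.
\end{lem}

\begin{proof}
The elements $a^{-1}s$, $s\in\Sigma\setminus\{a\}$, form a basis of $F^+$. If $\Lambda<1/2$, each has a lift with displacement at most $\Lambda$. If $\Lambda=1/2$, each has a lift with displacement at most $3/2$. Every element of $S$ is a product of at most two basis elements and their inverses, so $\Lambda\le\sigma\le6\Lambda$.

The function $\sum\mu(g)(x\cdot g-x)$ is constant because the action on the circle is harmonic. Its integral over a period is zero, because the integrals of $x\cdot g-x$ and $x\cdot g^{-1}-x$ are opposite.
\end{proof}

From now on we work with this lift when $M$ is the circle. When $M=\R$ we have $\sigma=\Lambda$.

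\subsection{Diffusion along reduced words}

\begin{lem}[Moments]\label{lem:moments}
Consider a harmonic action on $\R$. Let $y\in\R$, and let $v$ be uniform among the reduced words of length $2t$ that do not begin with a prescribed letter. Then
\[
 |\E(y\cdot v)-y|\le\sigma,\qquad \E(y\cdot v-y)^4\le Ct^2\sigma^4,\qquad \E(y\cdot v-y)^2\ge c(t-1)\sigma^2 .
\]
\end{lem}

\begin{proof}
Let $v_j$ be the prefix of $v$ of length $j$, let $v_{-1}$ be the prescribed letter, and put $f=f_y$. Given the past, $v_{j+1}$ is uniform among the $\beta$ neighbors of $v_j$ other than $v_{j-1}$. Hence
\[
 \frac{\beta f(v_j)-f(v_{j-1})}{\beta-1}
\]
is a martingale. It stays within $\sigma/2$ of $f(v_j)$ and has increments at most $2\sigma$. This gives the first inequality, and Azuma's inequality gives the second.

Put $V_j=\E(f(v_j)-y)^2$, and let $e(g)$ be the sum of $(f(g')-f(g))^2$ over the neighbors $g'$ of $g$. Harmonicity gives
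\[
 \beta(V_{j+1}-V_j)=(V_j-V_{j-1})+\E\,e(v_j)\qquad(j\ge1).
\]
Since $V_1\ge V_0=0$, induction yields $V_{j+1}-V_j\ge\E\,e(v_j)/\beta$. For even $j$, Lemma~\ref{lem:basic}(3) provides a neighbor $g$ of $v_j$ with $e(g)\ge\sigma^2/(8L^2)$. Either $g=v_{j-1}$, or $g=v_{j+1}$ with conditional probability $1/\beta$. Thus $\E\,e(v_{j-1})+\E\,e(v_{j+1})\ge c\sigma^2$. Sum over $j=2,4,\dots,2t-2$.
\end{proof}

Put $N=\lfloor n/2\rfloor$. In the rest of this section and in Proposition~\ref{prop:test}, probabilities refer to a word
\[
 w=g_1\cdots g_N,\qquad g_j\in S,
\]
chosen uniformly among the reduced words of length $2N$ that begin with $a$.

\begin{lem}[Spreading]\label{lem:spread}
There is $c_1\in(0,1)$ such that the following holds for all large $n$. For every nontrivial harmonic action on $M$ there is $y_0\in M$ such that, for every $x\in M$,
\[
 \Pr\bigl(w\text{ ends with }a\text{ and }\dist(x\cdot w,y_0)\ge c_1D\bigr)\ge c_1 .
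\]
\end{lem}

\begin{proof}
Let $\Lambda_0>0$ be a small constant, chosen in the first case below.

\emph{Case 1: $M=\R$ or $\Lambda\le\Lambda_0$.} Take any $y_0$, and let $\Theta\subset\R$ be its preimage. Let $X=y\cdot v$ be as in Lemma~\ref{lem:moments}, and let $z$ be a point of $\Theta$ nearest to $y$. For $t$ larger than a constant we have $\Var X\ge ct\sigma^2$, and therefore
\[
 \E(X-z)^4\le C\bigl(\E(X-z)^2\bigr)^2 .
\]
The Paley--Zygmund and Chebyshev inequalities give constants $c_2,C_2>0$ such that, with probability at least $c_2$,
\[
 |X-z|\ge c_2\sqrt t\,\sigma\qquad\text{and}\qquad|X-y|\le C_2\sqrt t\,\sigma .
\]
We may assume $c_2\le C_2$. Put $t=\lfloor\gamma D^2/\Lambda^2\rfloor$. Here $\gamma\le1/4$ is a constant so small that $C_2\sqrt t\,\sigma\le1/8$ in the circle case. On the event above we then have $\dist(X,\Theta)\ge c_2\sqrt t\,\sigma$.

Since $D/\Lambda\ge\min\{\sqrt n,1/\Lambda_0\}$, we can choose $\Lambda_0$ so that, for large $n$, the number $t$ is as large as required above and $c_2\sqrt t\ge2$. Condition on $g_1,\dots,g_{N-t-1}$ and apply the estimate to the next $t$ factors. The last factor ends with $a$ with conditional probability at least $\beta^{-2}$, and it moves the point by at most $\sigma$. The final distance to $\Theta$ is then at least $c_2\sqrt t\,\sigma/2\ge cD$.

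\emph{Case 2: $M=\R/\Z$ and $\Lambda>\Lambda_0$.} Consider the elements $\zeta^{-1}\zeta'$, where $\zeta,\zeta'$ are reduced words of length three ending with $a$. They include the conjugates by $a$ of $a^{-2}ba$ and of all $s^{-1}s'$ with $s,s'\ne a^{-1}$. The latter elements include $ba$ and all $a^{-1}s$ with $s\ne a^{-1}$. Hence the elements $\zeta^{-1}\zeta'$ generate $F^+$. Since $\delta$ is subadditive, there are $\zeta,\zeta'$ and $y_0$ with
\[
 \dist(y_0\cdot\zeta^{-1}\zeta',y_0)\ge c\Lambda\ge c\Lambda_0 .
\]
Condition on $u=g_1\cdots g_{N-2}$. As $2m\ge4$, there is a letter $s$ for which both $us\zeta$ and $us\zeta'$ are reduced. The map $\zeta^{-1}\zeta'$ is $L^3$-Lipschitz and takes $x\cdot us\zeta$ to $x\cdot us\zeta'$. So one of these two points is at distance at least $c\Lambda_0/(L^3+1)$ from $y_0$. The corresponding ending has conditional probability $\beta^{-4}$, and $D\le1$.
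\end{proof}

\section{A finite test for uniform displacement}\label{sec:test}

\subsection{The deterministic criterion}

Let $\mathcal B_n$ be the set of reduced words of length $2N$ that begin and end with $a$.

\begin{prop}[Finite test criterion]\label{prop:test}
For all large $n$ there is a nonempty family $\mathcal Q_n$ of at most $e^{Cn}$ subsets of $\mathcal B_n$, each with at least $c\beta^n$ elements, having the following property. For every nontrivial harmonic action on $M$ there is $y_0\in M$ such that, for every $x\in M$, some $Q\in\mathcal Q_n$ satisfies
\[
 \dist(x\cdot w,y_0)\ge cD\qquad\text{for all }w\in Q.
\]
\end{prop}

\begin{proof}
Fix the action, the point $y_0$ of Lemma~\ref{lem:spread}, and $x$. Lift to $\R$, and let $\Theta$ be the preimage of $y_0$. Let $K$ be a large integer depending only on $m$, put $\eta=D/(Kn)$, and consider the grid $x+\eta\Z$.

Put $I_0=\{x\}$, and let $I_j$ be the smallest interval with endpoints in the grid that contains $I_{j-1}\cdot g_j$. Then $x\cdot w\in I_N$. The interval $I_j$ is obtained from $I_{j-1}\cdot g_j$ by adding two intervals of length less than $\eta$, which depend only on $g_1,\dots,g_j$. Thus $|I_N|$ is the sum of the lengths of their images under $g_{j+1}\cdots g_N$, over $1\le j\le N$. Given $g_1,\dots,g_j$, this last word is uniform on a subset of a sphere containing at least half of the sphere. Lemma~\ref{lem:basic}(1) therefore gives
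\begin{equation}\label{eq:width}
 \E|I_N|\le4N\eta\le 2D/K .
\end{equation}

Call the situation \emph{periodic} if $M=\R/\Z$ and $\sqrt n\,\Lambda>1$. In the periodic case, declare every $w$ to be \emph{confined}. Otherwise $D=\sqrt n\,\Lambda$, and we call $w$ confined if all $I_j$ lie in $[x-KD,x+KD]$.

Suppose that $w$ is not confined. Let $j$ be the first index at which confinement fails, and let $y$ be an endpoint of $I_j$ outside this range. Both $x\cdot w$ and $y\cdot g_{j+1}\cdots g_N$ lie in $I_N$. Hence one of
\[
 |I_N|,\qquad|x\cdot w-x|,\qquad|y\cdot g_{j+1}\cdots g_N-y|
\]
exceeds $KD/3$. Apply \eqref{eq:width} to the first. Apply Lemma~\ref{lem:moments} to the other two, conditionally on $g_1$ and on $g_1,\dots,g_j$ respectively. This shows that $w$ is confined with probability $1-O(K^{-2})$.

Mark the grid points at distance at least $c_1D/2$ from $\Theta$. Let $Q$ be the set of confined $w\in\mathcal B_n$ for which all grid points of $I_N$ are marked. For $w\in Q$ we have
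\[
 \dist(x\cdot w,\Theta)\ge c_1D/2-\eta\ge c_1D/4 .
\]
The set $Q$ contains every confined word that satisfies the event of Lemma~\ref{lem:spread} and has $|I_N|\le c_1D/2$. For $K$ large, these words have probability at least $c_1/2$. Thus $|Q|\ge c\beta^n$.

It remains to count the sets $Q$ that arise. Identify the grid with $\Z$. The set $Q$ is determined by the marked points, together with the two nondecreasing maps attached to each $g\in S$ by rounding its values down and up.

In the nonperiodic case, we need these data only on the $O(K^2n)$ grid points of $[x-KD,x+KD]$, with values outside that range recorded as $\pm\infty$. In the periodic case $\eta=1/(Kn)$, the data are periodic with period $Kn$, and $\sigma\le3$. In either case we need boundedly many nondecreasing maps between intervals of $\Z$ of size $O(n)$, and one subset of such an interval. There are $e^{O(n)}$ possibilities.
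\end{proof}

\subsection{Probabilistic consequences}

\begin{proof}[Proof of Theorem~\ref{C}]
Put $\iota=n-2N\in\{0,1\}$. For $Q\in\mathcal Q_n$, the set $a^\iota Q$ consists of cyclically reduced words of length $n$, and it contains a proportion at least $c$ of all such words. The probability that $R$ misses one of these sets is at most $e^{Cn}(1-c)^q$. This is at most $e^{-cq/2}$ when $q/n$ exceeds a constant.

Suppose that $R$ meets them all, and fix a relator $r_i=a^\iota w_0$ with $w_0\in\mathcal B_n$. Given a nontrivial harmonic action, apply Proposition~\ref{prop:test} with $x=y_0\cdot w_0^{-1}$. We obtain a relator $r_j=a^\iota w$ with $\dist(x\cdot w,y_0)\ge cD$. Since $x\cdot w=y_0\cdot r_i^{-1}r_j$, the inequality follows. For the trivial action, $D=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Assume the conclusion of Theorem~\ref{C}, and let $G^+$ be the image of $F^+$ in $G_R$. The elements $r_i^{-1}r_j\in F^+$ are trivial in $G^+$. So every harmonic action that factors through $G^+$ has $D=0$ and is trivial. By Lemma~\ref{lem:model}, every orientation-preserving action of $G^+$ on the circle or the line is trivial.

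Since $\Z/2\Z$ acts by rotations, $G^+$ has no quotient of order two. Thus all its actions preserve orientation. Finally, $G^+$ has index at most two in $G_R$, and $G^+=G_R$ when $n$ is odd.
\end{proof}

\section{The closing criterion}\label{sec:closing}

This section is deterministic. We write a cyclically reduced relator as $r=s_1\cdots s_n$, with indices modulo $n$. The letter $s_\tau$ is read between the \emph{times} $\tau-1$ and $\tau$.

\begin{defn}[Window systems]\label{def:window}
Fix $p\ge2$ and an orientation-preserving action of $F$ on the circle. A \emph{window} of $r$ consists of times $\alpha<\alpha'<\omega'<\omega$ with $\omega'-\alpha'\ge6p$, and arcs $W_\tau$, $\alpha\le\tau\le\omega$, such that
\[
 W_{\tau-1}\cdot s_\tau=W_\tau\qquad(\alpha<\tau\le\omega).
\]
Its \emph{channel} is the time interval $[\alpha',\omega']$. Its \emph{blocks} are the arcs $W_\tau$ with $\tau$ in the channel, and the two \emph{terminal blocks} $S^1\setminus\Int W_\alpha$ and $S^1\setminus\Int W_\omega$.

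A \emph{window system} for $R$ consists of an action and two windows of each relator, occupying disjoint time intervals of the cyclic word, such that:
\begin{enumerate}
\item[(W1)] the blocks of all the windows are pairwise disjoint;
\item[(W2)] a block contains no endpoint of any arc $W_\tau$ of the system, other than the arc from which it is defined.
\end{enumerate}
\end{defn}

\begin{thm}[Closing criterion]\label{thm:closing}
If $R$ has overlaps less than $p$ and admits a window system, then $G_R$ embeds in $\Homeo_+(S^1)$.
\end{thm}

We fix such a system for the rest of the section.

\subsection{Satellites}

Let $Z$ be a block defined from $W_\tau$. The letters $s_{\tau+1}$, if $\tau<\omega$, and $s_\tau^{-1}$, if $\tau>\alpha$, are \emph{bound} at $Z$. All other letters are \emph{free} at $Z$. A bound letter carrying $Z$ to the adjacent block of a channel is a \emph{link}, with \emph{source} $Z$ and that block as \emph{target}. The other bound letters are \emph{gates}. Thus each terminal block and each end block of a channel has one gate, and the other blocks have none.

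For $s\in\Sigma$, let $\Phi_s$ consist of the endpoints of the arcs $W_{\tau-1}$ with $s_\tau=s$ and of the arcs $W_\tau$ with $s_\tau=s^{-1}$, where $\alpha<\tau\le\omega$ and the window ranges over the system. Then $\Phi_s\cdot s=\Phi_{s^{-1}}$. By (W2), the set $\Phi_s\cap Z$ is $\partial Z$ if $s$ is bound at $Z$, and is empty otherwise. Changing each $s$ away from $\Phi_s$ preserves the window system.

\begin{lem}[Satellites]\label{lem:satellites}
After such a change, every link is affine, and there are finitely many further arcs, called \emph{satellites}, with the following properties. They are disjoint from each other and from the blocks. Each has a \emph{height} in $\{1,\dots,n\}$ and a \emph{return letter}; blocks have height $0$.

Call a pair $(B,s)$ \emph{active} if $B$ is a block and $s$ is free at $B$, or if $B$ is a satellite of height less than $n$ and $s$ is not its return letter. For every active pair, $s$ is affine on $B$ and one of the following holds:
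\begin{enumerate}[(i)]
\item $B\cdot s$ is a satellite with return letter $s^{-1}$ and height one more than that of $B$;
\item $B\cdot s$ lies in the interior of a block whose gate is $s^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
First make the links affine. Let $\Psi_s$ be the union of $\Phi_s$ and the blocks at which $s$ is a link. We process the active pairs one at a time, enlarging the sets $\Psi_s$ and never again changing $s$ on $\Psi_s$. We keep the following property. If $s$ is a free letter at a block $B$, or a non-return letter at a satellite $B$, and $(B,s)$ has not been processed, then $B\cap\Psi_s=\varnothing$.

To process $(B,s)$, let $I$ be the component of $S^1\setminus\Psi_s$ containing $B$. Then $I\cdot s$ is a component of $S^1\setminus\Psi_{s^{-1}}$.

Suppose first that $I\cdot s$ is not contained in a single block or existing satellite. Since these are finitely many disjoint closed arcs, $I\cdot s$ contains an arc $B'$ disjoint from all of them and from all the finite sets $\Phi_{s'}$. Declare $B'$ to be a satellite as in~(i).

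Suppose instead that $I\cdot s$ lies in a block or satellite $Z$. Then $Z$ is not contained in $\Psi_{s^{-1}}$. So $s^{-1}$ is not a link or return letter at $Z$, and $(Z,s^{-1})$ has not been processed. On the other hand, $Z$ meets $\Psi_{s^{-1}}$, because it contains the endpoints of $I\cdot s$. Hence $Z$ is a block with gate $s^{-1}$. Choose any arc $B'\subset I\cdot s$.

In both cases, redefine $s$ on $I$ so that it maps $B$ affinely onto $B'$. Add $B$ to $\Psi_s$ and $B'$ to $\Psi_{s^{-1}}$. The stated property persists, and the process ends because heights are bounded.
\end{proof}

Denote the resulting action by $\rho_0$. Until Subsection~\ref{subsec:solve}, all images are taken under $\rho_0$.

\subsection{Crossings and shadows}

In each channel, \emph{mark} the five links between the times $\alpha'+ip-1$ and $\alpha'+ip$, $1\le i\le5$, together with their inverses. In order, we call them \emph{neutral}, \emph{early}, \emph{central}, \emph{late} and \emph{neutral}.

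A \emph{run} along $r$ is a sequence of consecutive links whose letters are consecutive letters of $r$, at specified times. It is \emph{native} if each of its links is the link $W_{\tau-1}\to W_\tau$ of a channel of $r$, used at its own time $\tau$. Since overlaps are less than $p$, a run of at least $p$ links is native. Consequently:
\begin{equation}\label{eq:runs}
\begin{gathered}
\text{a run containing two marked links, or a marked link}\\
\text{and an end block of the channel, is native.}
\end{gathered}
\end{equation}

A \emph{crossing} of $r$ at time $\tau$ is a marked link, in any channel of any relator, whose letter is $s_\tau$. A crossing that is not native is \emph{foreign}.

\begin{lem}[Tracking]\label{lem:track}
Let $T$ be the target of a foreign crossing of $r$ at time $\tau$, or the terminal block at the last time $\tau$ of a window of $r$. Put $T_t=T\cdot s_{\tau+1}\cdots s_t$. Say that $T$ is \emph{captured} at the first time $t\ge\tau$ in a channel of $r$ for which $T_t$ meets $W_t$. For $t\le\tau+n$, up to and including the time of capture, the following hold.
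\begin{enumerate}[(1)]
\item The arc $T_t$ lies in a block or a satellite, and the map $T\to T_t$ is affine.
\item None of the steps $\tau+1,\dots,t$ follows a marked link.
\item If $t>\tau$ and $T_t$ lies in a block $Z$, then either the last step followed a link, or $s_t^{-1}$ is the gate at $Z$ and $T_t\subset\Int Z$.
\end{enumerate}
Capture can occur only at the first time $t>\tau$ of a channel, and then $T_t\subset\Int W_t$.
\end{lem}

\begin{proof}
If $T$ is the target of a foreign crossing, then by \eqref{eq:runs} the run beginning with that crossing reaches neither another marked link nor an end block. It therefore leaves the channel by a free letter. If $T$ is a terminal block, the next letter is already free.

From then on we apply Lemma~\ref{lem:satellites}. Since $r$ is cyclically reduced, an arc that has just entered a satellite does not use the return letter. An arc that has just entered a block through its gate does not leave through that gate. If this block is terminal, the next letter is free. Otherwise the arc may follow a run starting at an end block. Before capture this run is not native, so by \eqref{eq:runs} it leaves by a free letter before reaching a marked link. Each step is affine, and heights never exceed the number of steps. This proves (1)--(3).

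The arc $T$ is not captured at time $\tau$. Indeed, if the target of a crossing at time $\tau$ is the block $W_\tau$, then the crossing is native. Whether $T_t$ meets $W_t$ does not change along a channel, so capture occurs at a first time $t=\alpha'$. The only link into $W_{\alpha'}$ has letter $s_{\alpha'+1}^{-1}\ne s_{\alpha'}$. Part~(3) now gives $T_t\subset\Int W_t$.
\end{proof}

The same lemma applies to $r^{-1}$, that is, backwards in time.

Rotate $r$ so that $s_1$ is the central link of one of its channels, called channel~$1$. Let channel~$2$ be the other one, and let channel~$3$ be channel~$1$ translated by $n$ in time. Pull arcs back to time $0$ using $\rho_0$. All the arcs $W_\tau$ of the window containing channel~$i$ pull back to one arc $E_i$, and $E_3=E_1\cdot r^{-1}$. The \emph{shadow} of a crossing at time $\tau\in[1,n]$ is the pullback of its source from time $\tau-1$ to time $0$.

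For $i=1,2$, the \emph{$i$-th half} of $r$ runs from the central link of channel~$i$, included, to the central link of channel~$i+1$, excluded.

\begin{lem}[Shadows]\label{lem:shadows}
Let $i\in\{1,2\}$.
\begin{enumerate}[(1)]
\item We have $\Int E_i\cup\Int E_{i+1}=S^1$.
\item Let $j\in\{i,i+1\}$. The shadow of a foreign crossing in the $i$-th half is either disjoint from $E_j$ or contained in $\Int E_j$. In the second case, the intervening letters map its source affinely into each block of channel~$j$. The first case holds if the crossing occurs at the time of a link of channel~$j$.
\item The shadows of the foreign crossings in the $i$-th half are pairwise disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
For part~(1), track the terminal block at the end of window~$i$ to the first time $\alpha$ of window~$i+1$. It is not captured on the way. The terminal block at time $\alpha$ has no links, and its gate is $s_{\alpha+1}\ne s_\alpha^{-1}$. By Lemma~\ref{lem:track}(1) and~(3), the tracked arc is disjoint from that block. This is the assertion.

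Part~(2) is Lemma~\ref{lem:track}, applied forwards for $j=i+1$ and backwards for $j=i$.

For part~(3), distinct crossings at the same time have distinct sources. Suppose that foreign crossings at times $\tau<\tau'$ in the $i$-th half have intersecting shadows. By Lemma~\ref{lem:track}(1) and~(2), the target of the first is captured by time $\tau'-1$. Only channel~$i+1$ can capture it, so the first shadow lies in $E_{i+1}$. But $\tau'$ is then the time of a link of channel~$i+1$, so the second shadow is disjoint from $E_{i+1}$. This is a contradiction.
\end{proof}

\subsection{Solving the relations}\label{subsec:solve}

For each marked link $e$, oriented as in its own relator, choose an orientation-preserving homeomorphism $h_e$ of its source. Take $h_e=\mathrm{id}$ for the neutral links. Define an action $\rho$ of $F$ by precomposing each such link with $h_e$, changing the inverse link accordingly, and leaving $\rho_0$ unchanged elsewhere. Each $\rho(s)$ agrees with $\rho_0(s)$ on $\Phi_s$.

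\begin{prop}[Solution of the equations]\label{prop:solve}
The maps $h_e$ can be chosen so that $\rho(r)=\mathrm{id}$ for every relator $r$.
\end{prop}

\begin{proof}
Write $\rho(s)=k_s\rho_0(s)$, so that $k_s$ is supported on the sources of the marked links with letter $s$. Moving all the factors $\rho_0(s)$ to the right expresses $\rho(r)\rho_0(r)^{-1}$ as a product, in time order, of one factor for each crossing. This factor is supported on the shadow of the crossing. Transported to the source, it is an affine conjugate of the corresponding $h_e^{\pm1}$.

Consider the $i$-th half. Its possibly nontrivial native factors are the central and late factors $H_i,H_i'$ of channel~$i$ and the early factor $H_i''$ of channel~$i+1$. The foreign factors commute with one another, by Lemma~\ref{lem:shadows}(3). Let $P_i'$ be the product of those whose shadows lie in $\Int E_i$, and let $P_i''$ be the product of the others. The latter shadows are disjoint from $E_i$ and lie in $\Int E_{i+1}$.

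By Lemma~\ref{lem:shadows}(2), a foreign factor occurring no later than $H_i'$ is supported away from $E_i$, and so commutes with $H_i$ and $H_i'$. Likewise, a foreign factor occurring no earlier than $H_i''$ commutes with $H_i''$. Hence the product over the $i$-th half is
\[
 H_i\,(H_i'P_i')\,(P_i''H_i'').
\]
It therefore suffices to solve, for every relator,
\begin{equation}\label{eq:system}
 H_1H_2\,\rho_0(r)=\mathrm{id},\qquad H_i'=(P_i')^{-1},\qquad H_i''=(P_i'')^{-1}\qquad(i=1,2).
\end{equation}

The first equation involves only the central links of $r$. By Lemma~\ref{lem:shadows}(1), both the arc $J=S^1\setminus\Int E_1$ and the arc $J\cdot\rho_0(r)^{-1}=S^1\setminus\Int E_3$ lie in $\Int E_2$. So there is a homeomorphism $H_2$ supported on $E_2$ that agrees with $\rho_0(r)^{-1}$ on $J$. Then $H_1=(H_2\rho_0(r))^{-1}$ is supported on $E_1$. This fixes $h_e$ for all central links.

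Each early or late link $e$ is the left side of exactly one remaining equation. Identify every block affinely with $[0,1]$. By Lemma~\ref{lem:shadows}, that equation prescribes $h_e$ as follows. It is the identity outside finitely many fixed disjoint closed intervals in $(0,1)$, and on each of them it is a rescaled copy of some $h_{e'}^{\pm1}$.

The group $\Homeo_+([0,1])$ is complete for the metric
\[
 \max\{\|h-\tilde h\|_\infty,\ \|h^{-1}-\tilde h^{-1}\|_\infty\}.
\]
Give the space of tuples $(h_e)$, indexed by the early and late links, the maximum metric. The right sides of the equations define a self-map of this space. Its Lipschitz constant is at most the largest length of the finitely many intervals above, which is less than $1$. Its fixed point solves \eqref{eq:system}.
\end{proof}

\subsection{Faithfulness}

\begin{proof}[Proof of Theorem~\ref{thm:closing}]
By Proposition~\ref{prop:solve}, $\rho$ is an action of $G_R$. By Proposition~\ref{prop:orders}(2), it suffices to find a point with left-orderable stabilizer. We begin with two observations.

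First, every $\rho$-trajectory of a relator follows one of its two channels natively. Indeed, $\rho$ maps each $W_{\tau-1}$ onto $W_\tau$. It also agrees with $\rho_0$ along the terminal block tracked in the proof of Lemma~\ref{lem:shadows}(1), because that block follows no marked link. So a trajectory that misses the first window enters the second.

Second, consider a foreign crossing whose link $e$ is neutral. By Lemma~\ref{lem:shadows}, it is captured forwards or backwards; fix one such direction. After capture, the first marked link it meets is a native neutral link $e'$. Along this whole path $\rho=\rho_0$. We obtain an affine map from the source of $e$ into the interior of the source of $e'$, where both links are now oriented as in their own relators.

There are finitely many such maps, and each is a contraction in the coordinates $[0,1]$. A composition of them that returns to its initial block has exactly one fixed point. The set of all these fixed points is countable. Choose $x\in S^1$ whose orbit avoids it.

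Let $X$ be the cover of the presentation complex corresponding to the stabilizer of $x$. Its vertices are the points of the orbit, and its $2$-cells are the $\rho$-trajectories of the relators. We claim that every finite nonempty set $\mathcal F$ of $2$-cells has an edge that is traversed exactly once in total.

Suppose not. Let $\mathcal E$ be the set of edges at which a cell of $\mathcal F$ natively traverses a neutral link. It is finite, and it is nonempty by the first observation. An edge of $\mathcal E$ determines the link, the relator and the time, so it has only one native traversal. Its second traversal by a cell of $\mathcal F$ is therefore foreign. By the second observation, that cell leads to an edge of $\mathcal E$ whose position is the image of the original position under one of our contractions. This defines a self-map of $\mathcal E$. A periodic element gives a point of the orbit fixed by a composition of the contractions, contrary to the choice of $x$.

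By the claim, every finite connected subcomplex of $X$ collapses to a graph. Hence $\pi_1X$ is a direct limit of free groups, and it is left-orderable by Proposition~\ref{prop:orders}(1).
\end{proof}

\section{Windows in random relators}\label{sec:windows}

\subsection{Folds}

Fix integers $\kappa\ge1$ and $3\le d\le p$, and put $k=2\kappa+1$. An \emph{arm} is a reduced word of length $5p-1$ that contains neither $a^{\kappa+1}$ nor $a^{-\kappa-1}$, and that has the letter $b$ in positions $p$, $5p-d$ and $5p-1$. Its \emph{tag} is its suffix of length $d$. A \emph{fold} is a word
\[
 u\,a^k\,\tilde u^{-1},
\]
where $u$ and $\tilde u$ are arms with the same tag. This is also called the tag of the fold. Folds are reduced words.

\begin{prop}[Folds give windows]\label{prop:folds}
Suppose that $R$ has overlaps less than $p$. Suppose also that each cyclic relator contains two folds, separated on both sides by at least one letter, and that the $2q$ tags are distinct. Then $R$ admits a window system.
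\end{prop}

\begin{proof}
\emph{The action.} Put $\Sigma'=\Sigma\setminus\{a^{\pm1}\}$. Choose an arc $O_0\subset\R/\Z$ of length less than $1/k$, and put $O_i=O_0+i/k$. Choose pairwise disjoint arcs $J_s\subset\Int O_0$ for $s\in\Sigma'$. Let each $s\in\Sigma'$ map $S^1\setminus\Int J_{s^{-1}}$ onto $J_s$. Let $a$ act as rotation by $1/k$ outside $\Int O_\kappa$. Its restriction $O_\kappa\to O_{\kappa+1}=O_{-\kappa}$ is chosen below.

Call a reduced word $z$ \emph{tame} if its first letter $s$ lies in $\Sigma'$ and it contains neither $a^{\kappa+1}$ nor $a^{-\kappa-1}$. Put
\[
 \Cyl(z)=(S^1\setminus\Int J_{s^{-1}})\cdot z .
\]
Induction on $|z|$ shows that $\Cyl(z)\subset J_{s'}$ if $z$ ends with $s'\in\Sigma'$, and that $\Cyl(z)\subset\Int O_i$ if $z$ ends with a maximal power $a^i$, $0<|i|\le\kappa$. The induction never uses $a$ on $O_\kappa$ or $a^{-1}$ on $O_{-\kappa}$. Hence these arcs do not depend on the postponed choice.

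For tame words $z,z'$ we have the usual ping-pong alternatives.
\begin{enumerate}[(i)]
\item If $z'$ is a proper suffix of $z$, then $\Cyl(z)\subset\Int\Cyl(z')$.
\item If neither is a suffix of the other, then $\Cyl(z)\cap\Cyl(z')=\varnothing$.
\end{enumerate}
For (i), write $z=z_1z'$; the arc $\Cyl(z_1)$ is disjoint from $J_{s^{-1}}$, where $s$ is the first letter of $z'$. For (ii), cancel the longest common suffix. The remaining words have different last letters, so their cylinders lie in disjoint arcs among the $J_s$ and the $O_i$ with $i\ne0$.

Consider one of the chosen folds. Write $u=u_1u_2$ and $\tilde u=\tilde u_1\tilde u_2$ with $|u_1|=|\tilde u_1|=p-1$, so that $u_2$ and $\tilde u_2$ begin with $b$. Its four \emph{rays} are the tame words
\[
 b^{-1}u_1^{-1},\qquad u_2a^{\kappa},\qquad\tilde u_2a^{-\kappa},\qquad b^{-1}\tilde u_1^{-1},
\]
regarded as occurrences in the relator or its inverse. If $y$ is the tag, then
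\[
 \Cyl(u_2a^\kappa)\subset\Cyl(y)+\kappa/k,\qquad
 \Cyl(\tilde u_2a^{-\kappa})\subset\Cyl(y)-\kappa/k .
\]
The arcs $\Cyl(y)\subset O_0$ for the $2q$ tags are pairwise disjoint by~(ii). So the arcs $\Cyl(u_2a^\kappa)$ appear in $O_\kappa$ in the same order as the arcs $\Cyl(\tilde u_2a^{-\kappa})$ appear in $O_{-\kappa}$. Choose $a$ on $O_\kappa$ to map each of the former onto the corresponding one of the latter.

\emph{The windows.} At the beginning of the fold take
\[
 W_\alpha=S^1\setminus\Int\Cyl(b^{-1}u_1^{-1}),
\]
and transport this arc along the fold. While $u_1$ is read, it is the closed complement of the cylinder of a shorter and shorter prefix of the first ray. It then runs through the cylinders of the prefixes of $u_2a^\kappa$. The middle letter $a$ takes it to $\Cyl(\tilde u_2a^{-\kappa})$, and the same process continues in reverse along the last two rays.

Thus the times of the fold correspond bijectively to the nonempty prefixes $z$ of its rays, and $\partial W_\tau=\partial\Cyl(z)$. Let the channel consist of the times corresponding to prefixes of length at least $p$ of the two middle rays. It has $6p+k$ links. Every block, including the terminal ones, is $\Cyl(z)$ for a prefix $z$ of a ray with $|z|\ge p$.

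Let $z$ be such a prefix, and let $z'$ be any other nonempty prefix of a ray of any chosen fold. Then $z$ is not a suffix of $z'$. Otherwise their last $p$ letters would be the same occurrence. Distinct rays share at most one letter of a relator, so $z$ and $z'$ would be the same prefix of the same ray.

By (i) and (ii), the arc $\Cyl(z)$ is either disjoint from $\Cyl(z')$ or contained in its interior. This gives (W2). If also $|z'|\ge p$, symmetry excludes the second possibility, which gives (W1).
\end{proof}

\subsection{Proof of the existence theorem}

\begin{proof}[Proof of Theorem~\ref{B}]
Put $p=\lceil200\log n\rceil$. Since $q\le n$, Lemma~\ref{lem:overlap} shows that $R$ has overlaps less than $p$ with probability $1-O(n^{-3})$.

Let $\kappa$ be the least integer with $\beta^\kappa\ge20\beta^5p$. Let $d$ be the least integer with $\beta^d\ge8\beta^6q$. For large $n$ we have $3\le d\le p$ and $k\le p$, and
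\[
 \beta^k\le C(\log n)^2,\qquad\beta^d\le Cq .
\]

A uniform reduced word of length $5p-1$ has the three prescribed letters $b$ with probability at least $\beta^{-6}$. It contains $a^{\pm(\kappa+1)}$ with probability at most $10p\beta^{-\kappa-1}\le\beta^{-6}/2$. So the number $A$ of arms is at least $\beta^{5p-7}/2$. The number $A_y$ of arms with tag $y$ is at most $\beta^{5p-1-d}$.

Let $\mathcal Y$ be any set of at most $2q$ tags. By the choice of $d$, we have $\sum_{y\in\mathcal Y}A_y\le A/2$. There are at most $\beta^d$ tags. By the Cauchy--Schwarz inequality, the number of folds with tag outside $\mathcal Y$ is
\[
 \sum_{y\notin\mathcal Y}A_y^2\ge\frac{A^2}{4\beta^d}\ge c\beta^{10p-d}.
\]

Folds have length $\ell=10p-2+k$. Generate a uniform reduced word of length $n$ letter by letter, and divide it into consecutive slots of length $\ell+1$. Whatever the preceding letters, a slot consists of one letter followed by a given fold with conditional probability at least $\beta^{-\ell-1}$. So it consists of one letter followed by a fold with tag outside $\mathcal Y$ with conditional probability at least
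\[
 c\beta^{-d-k}\ge\frac{c}{q(\log n)^2}.
\]

Expose the relators one at a time, and look for one fold in the first half of the slots and one in the second half. At each stage, let $\mathcal Y$ be the set of tags already used. Each half has at least $cn/\log n$ slots. Conditioning a word to be cyclically reduced increases the probability of failure by a factor at most $3/2$. Hence the probability that one of the $2q$ searches fails is at most
\[
 3q\exp\left(-\frac{cn}{q(\log n)^3}\right)\le3n\exp\bigl(-c(\log n)^2\bigr),
\]
which tends to $0$.

When all the searches succeed, the initial letters of the slots separate the folds, and the tags are distinct. Proposition~\ref{prop:folds} gives a window system, and Theorem~\ref{thm:closing} embeds $G_R$ in $\Homeo_+(S^1)$.
\end{proof}

\section{Disclosure of AI use}

This paper was written by an AI system. Its proofs have not been refereed or machine-checked.

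\end{document}
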